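\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,xspace}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ol}{\overline}
\newcommand{\defbold}{\textbf}
\newcommand{\inv}{^{-1}}
\newcommand{\tdlc}{t.d.l.c.\@\xspace}
\newcommand{\con}{\mathrm{con}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\grp}[1]{\langle #1 \rangle}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\begin{document}

\title{Tidy subgroups along geodesics and the Howe--Moore property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
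A locally compact group has the Howe--Moore property if, in every unitary representation without non-zero invariant vectors, the matrix coefficients vanish at infinity. In such a group every proper open subgroup is compact. We prove the converse for totally disconnected groups that have no compact open normal subgroup and in which Willis's factorization of tidy subgroups can be arranged along paths in all directions.

This determines which groups have the Howe--Moore property among the closed cocompact groups of tree automorphisms with an independence property, and among the Weyl-transitive groups on thick locally finite buildings. In particular, the property holds for the Burger--Mozes groups $U(F)^+$ with $F$ primitive and not regular, and for complete Kac--Moody groups of compact hyperbolic type over finite fields of order at least $4$. These appear to be the first examples beyond simple Lie groups, simple algebraic groups and boundary-$2$-transitive groups on trees. Some of them are not of type~I, and others are one-ended hyperbolic groups with property~(T).
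\end{abstract}

\section{Introduction}

\subsection{Background and scope}

Willis \cite{Willis} showed that every element $g$ of a totally disconnected, locally compact (\tdlc) group has a tidy subgroup. This is a compact open subgroup that factorizes into a part enlarged by $g$ and a part shrunk by $g$. For groups acting on non-positively curved spaces, Reid \cite{Reid} translated the theory into geometry. For instance, under mild assumptions the fixator of a long enough segment of an axis of $g$ is tidy for $g$ \cite[Corollary~1.11]{Reid}, and a hyperbolic isometry has scale $1$ exactly when its repelling point has open stabilizer \cite[Theorem~1.4]{Reid}.

Such statements describe the group along one periodic geodesic. For most groups acting on trees or buildings, however, a typical geodesic is not the axis of any element. In this article we ask for tidiness along all geodesics at once, and use it to control unitary representations at infinity.

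A unitary representation $\pi$ of a locally compact group $G$ is \defbold{mixing} if every matrix coefficient $g \mapsto \ip{\pi(g)x}{y}$ vanishes at infinity. The group has the \defbold{Howe--Moore property} if every unitary representation without non-zero invariant vectors is mixing. It follows that every ergodic probability-measure-preserving action of $G$ is mixing, and so remains ergodic on every non-compact closed subgroup.

Up to minor variations, the known non-compact examples are:
\begin{itemize}
\item connected simple Lie groups with finite centre, and isotropic simple algebraic groups over local fields \cite{HoweMoore};
\item closed topologically simple groups of tree automorphisms that act $2$-transitively on the boundary \cite{LM,BM2}.
\end{itemize}
Each of these has a Cartan decomposition $G = KAK$, with $K$ compact and $A$ abelian. The proofs use this to reduce to sequences in $A$, and then apply Mautner's lemma to contraction groups; see \cite{Ciobotaru1} for a uniform treatment. Whether there are essentially different examples has been a natural question since at least \cite{CCLTV,CDM}.

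There is an easy necessary condition: every proper open subgroup must be compact (Lemma~\ref{lem:necessary}). By Reid's criterion, hyperbolic isometries of scale $1$ are a typical source of failure. Two families are known to satisfy the condition without having a Cartan decomposition. Caprace--De Medts \cite{CDM} verified it for simple locally primitive groups on trees with Tits' independence property, and Caprace--Marquis \cite{CM} verified it for complete Kac--Moody groups of compact hyperbolic type. We show that the necessary condition is sufficient in a class of groups containing both families.

\subsection{Tidy paths}

\begin{defn}\label{defn:path}
Let $G$ be a \tdlc group. A sequence $(U_0,\dots,U_n)$ of compact open subgroups is \defbold{tidy} if
\[
U_j = (U_0 \cap \dots \cap U_j)(U_j \cap \dots \cap U_n) \qquad (0 \le j \le n).
\]
Let $V$ be a compact open subgroup and $C$ a compact set containing $V$. A \defbold{$(V,C)$-path} of length $n$ is a sequence $(h_j,U_j)_{0 \le j \le n}$ of elements and compact open subgroups such that
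\[
h_0 = 1, \qquad h_{j-1}\inv h_j \in C, \qquad V \le h_j\inv U_j h_j \subseteq C.
\]
The path \defbold{ends} at $h_n$, and it is \defbold{tidy} if $(U_0,\dots,U_n)$ is tidy. We say that $G$ \defbold{has tidy paths} if, for some pair $(V,C)$, every element of $G \setminus C$ is the end of a tidy $(V,C)$-path.
\end{defn}

If $U$ is tidy for $g$ in the sense of Willis, then $(g^j, g^jUg^{-j})_{0 \le j \le n}$ is a tidy path ending at $g^n$. The definition asks that every element can be reached in this manner with steps of bounded size, but it allows the steps to vary. In geometric examples, the $U_j$ are the fixators of a segment of fixed length that slides along a geodesic (Proposition~\ref{prop:geometric}). Our main result is the following.

\begin{thm}[See Section~\ref{sec:open}]\label{thm:main}
Let $G$ be a \tdlc group that has tidy paths and has no compact open normal subgroup. Then $G$ has the Howe--Moore property if and only if every proper open subgroup of $G$ is compact.
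\end{thm}

\subsection{Groups acting on trees}

For trees, tidy paths are supplied by the independence properties $(P_k)$ of Banks--Elder--Willis \cite{BEW}, of which $(P_1)$ is Tits' property \cite{Tits}. The scale function of groups with Tits' property has recently been studied in \cite{CFT}. Here we find that the Howe--Moore property can be read off from the contraction groups of single hyperbolic elements.

\begin{thm}[See Section~\ref{sec:trees}]\label{thm:trees}
Let $T$ be a locally finite tree. Let $G \le \Aut(T)$ be closed, non-compact and cocompact, with property $(P_k)$ for some $k \ge 1$. Then the following are equivalent:
\begin{enumerate}[(i)]
\item $G$ has the Howe--Moore property;
\item every proper open subgroup of $G$ is compact;
\item for every hyperbolic $g \in G$, the groups $\con(g)$ and $\con(g\inv)$ generate a dense subgroup of $G$.
\end{enumerate}
\end{thm}

For $k=1$ there is a local criterion. The \defbold{local action} at a vertex is the permutation group induced by its stabilizer on the incident edges.

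\begin{cor}[See Section~\ref{sec:trees}]\label{cor:primitive}
Let $T$ be a locally finite tree with all degrees at least $3$. Let $G \le \Aut(T)$ be a closed subgroup with property $(P_1)$, acting without inversions and with transitive local actions. Then $G$ has the Howe--Moore property if and only if its local actions are primitive and not regular.

In particular, for every finite permutation group $F$ that is primitive and not regular, the Burger--Mozes group $U(F)^+$ has the Howe--Moore property.
\end{cor}

\begin{rem}
The previously known Howe--Moore groups are all of type~I. For boundary-$2$-transitive groups on trees, this is a recent theorem of Houdayer--Morando \cite{HMo}. By contrast, $U(F)^+$ is not of type~I when $F$ is primitive, not regular and not $2$-transitive \cite{HR,CKM}. So the Howe--Moore property does not imply type~I.

For primitive $F$, Ciobotaru proved that the parabolically induced representations of $U(F)^+$ are mixing \cite{Ciobotaru2}, and obtained a relative form of the Howe--Moore property \cite{Ciobotaru3}. One version of the preprint \cite{Ciobotaru3} also announces that the property itself fails when $F$ is not $2$-transitive. That statement is incompatible with Corollary~\ref{cor:primitive}. For this reason, Example~\ref{ex:pentagon} repeats the key estimates explicitly for the smallest such group.
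\end{rem}

\subsection{Groups acting on buildings}

A group of type-preserving automorphisms of a building is \defbold{Weyl-transitive} if it is transitive on the ordered pairs of chambers at each given Weyl distance. Strongly transitive groups are Weyl-transitive.

\begin{thm}[See Section~\ref{sec:buildings}]\label{thm:buildings}
Let $X$ be a thick locally finite building of type $(W,S)$, with $S$ finite and $W$ infinite. Let $G$ be a \tdlc group acting properly, continuously and Weyl-transitively on $X$. Then $G$ has tidy paths. Moreover, $G$ has the Howe--Moore property if and only if both of the following hold:
\begin{enumerate}[(a)]
\item $W_J$ is finite for every proper subset $J$ of $S$;
\item $G$ has no proper open subgroup of finite index.
\end{enumerate}
\end{thm}

Condition (a) says that $(W,S)$ is irreducible affine or compact hyperbolic \cite[Chapter~6]{Humphreys}. The affine case gives a new proof of the classical theorems for non-Archimedean simple groups and for boundary-$2$-transitive groups.

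By a complete Kac--Moody group we mean the closure of a simply connected Kac--Moody group in the automorphism group of its positive building. Over $\mathbb{F}_q$ with $q \ge 4$, such a group is topologically simple if its type is irreducible \cite{Remy}. Hence we obtain the following.

\begin{cor}\label{cor:KM}
A complete Kac--Moody group of irreducible non-spherical type over $\mathbb{F}_q$, $q \ge 4$, has the Howe--Moore property if and only if its Weyl group is affine or compact hyperbolic.
\end{cor}

In the compact hyperbolic case with $|S| \ge 3$, these groups are Gromov-hyperbolic and one-ended. They have property (T) when $q$ is large \cite{DJ}.

\subsection{Rates of decay}

The method also gives exponential decay. For groups with property (T), we obtain an analogue of Cowling's theorem \cite{Cowling} on simple Lie groups. A vector is \defbold{smooth} if its stabilizer is open.

\begin{thm}[See Section~\ref{sec:open}]\label{thm:rates}
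Let $G$ be as in Theorem~\ref{thm:main}, with every proper open subgroup compact. Fix a compact open subgroup $V$, and the word length $|\cdot|$ of a compact generating set. Let $\pi$ be a unitary representation such that $\pi \otimes \ol{\pi}$ does not have almost invariant vectors. Then there are $A,\epsilon > 0$ such that
\[
|\ip{\pi(g)x}{y}| \le A\,|V:V'|\,e^{-\epsilon|g|}\,\|x\|\|y\| \qquad (g \in G)
\]
whenever $x$ and $y$ are fixed by an open subgroup $V'$ of $V$.

If $G$ has property (T), then a single pair $(A,\epsilon)$ works for all unitary representations without non-zero invariant vectors. In that case there is $p<\infty$ such that, in all these representations, the coefficients of smooth vectors lie in $L^p(G)$.
\end{thm}

The proofs do not use Mautner's lemma. Along a tidy path, a matrix coefficient is computed by a product of orthogonal projections, as in the usual multiplication rule for Iwahori--Hecke algebras. The hypothesis on open subgroups forces every sufficiently long stretch of the path to generate $G$. The successive projections of a vector then behave like the solution of a heat equation with variable coefficients, and tend to zero in norm.

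This last step is a relative of Sakai's theorem \cite{Sakai} on products of finitely many projections, each recurring with bounded gaps. Without bounded gaps, such products converge weakly \cite{AA} but need not converge in norm \cite{KM}. Finally, we pass from one compact open subgroup to all smooth vectors by averaging in $\pi \otimes \ol{\pi}$, a familiar device (compare \cite{CHH}).

\begin{rem}
We do not know whether the assumption of tidy paths can be removed from Theorem~\ref{thm:main}. Our results say nothing about discrete groups. They also do not decide whether a non-discrete compactly generated simple \tdlc group can be uniscalar.
\end{rem}

\section{Preliminaries}

\subsection{Scale theory}

Let $G$ be a \tdlc group and let $g \in G$. Given a closed subgroup $H$ normalized by $g$, write $\con(g/H)$ for the set of $x \in G$ such that $g^nxg^{-n}H \rightarrow H$ in $G/H$ as $n \rightarrow +\infty$. The \defbold{contraction group} is $\con(g) = \con(g/\{1\})$. The following facts are needed only for part (iii) of Theorem~\ref{thm:trees}.

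\begin{lem}\label{lem:scale}
Let $G$ be a \tdlc group and let $g \in G$.
\begin{enumerate}[(i)]
\item \textup{(\cite{Willis})} There is a compact open subgroup $U$ with $U = U_+U_-$, where $U_+ = \bigcap_{n \ge 0}g^nUg^{-n}$ and $U_- = \bigcap_{n \le 0}g^nUg^{-n}$.
\item \textup{(\cite[Proposition~3.24]{BW})} The group $\con(g)$ has compact closure if and only if $g\inv Ug \le U$ for some compact open subgroup $U$, that is, if and only if $g\inv$ has scale $1$.
\item \textup{(\cite[Theorem~3.8]{BW}, \cite{Jaworski})} If $H$ is closed and normalized by $g$, then $\con(g/H) = \con(g)H$.
\end{enumerate}
\end{lem}

\subsection{Unitary representations}

All representations are unitary and strongly continuous. Compact groups carry their Haar probability measure. Given a representation $\pi$ and a compact subgroup $K$, write $P_K = \int_K \pi(k)\,dk$ for the orthogonal projection onto the $K$-fixed vectors. Then $\pi(g)P_K\pi(g)\inv = P_{gKg\inv}$, and
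\begin{equation}\label{eq:fixed}
\|x - P_Kx\| \le \sup_{k \in K}\|\pi(k)x - x\| \le 2\|x - P_Kx\|.
\end{equation}

If $G$ is a \tdlc group, the smooth vectors of any representation are dense. A finite-dimensional representation of $G$ has open kernel, because Lie groups have no small subgroups. A representation $\pi$ is \defbold{weakly mixing} if it has no non-zero finite-dimensional subrepresentation. Equivalently, $\pi \otimes \ol{\pi}$ has no non-zero invariant vector \cite[Appendix~A.1]{BHV}.

\begin{lem}[See also \cite{CCLTV}]\label{lem:necessary}
If $G$ has the Howe--Moore property, then every proper open subgroup $O$ of $G$ is compact.
\end{lem}

\begin{proof}
The vector $\delta_O \in \ell^2(G/O)$ is not $G$-invariant. Its component $x$ orthogonal to the invariant vectors is therefore non-zero. The coefficient of $x$ vanishes at infinity and equals $\|x\|^2$ on the closed set $O$, so $O$ is compact.
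\end{proof}

\begin{lem}\label{lem:average}
Let $\pi$ be a representation of a \tdlc group $G$, let $g \in G$, and let $x$ and $y$ be fixed by a compact open subgroup $V'$. Let $U \ge V'$ and $U' \ge gV'g\inv$ be compact open subgroups. Then, with the projections taken in $\sigma = \pi \otimes \ol{\pi}$,
\[
|\ip{\pi(g)x}{y}|^2 \le |U:V'|\;|U':gV'g\inv|\;\|x\|^2\;\|P_{U'}P_U(y \otimes \ol{y})\|.
\]
\end{lem}

\begin{proof}
We have
\[
\ip{\sigma(g)(x \otimes \ol{x})}{P_{U'}P_U(y \otimes \ol{y})} = \int_{U'}\int_U |\ip{\pi(u'g)x}{\pi(u)y}|^2\,du\,du'.
\]
The integrand is non-negative, and it equals $|\ip{\pi(g)x}{y}|^2$ when $u \in V'$ and $u' \in gV'g\inv$. Now apply the Cauchy--Schwarz inequality to the left-hand side.
\end{proof}

\subsection{Tidy sequences}

We allow infinite $(V,C)$-paths, defined in the same way as finite ones. If $(h_j,U_j)_j$ is a $(V,C)$-path, then so is $(h_a\inv h_{a+j},\, h_a\inv U_{a+j}h_a)_j$ for each index $a$. We call this the path \defbold{based at $a$}.

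\begin{lem}\label{lem:paths}
Let $G$ be a \tdlc group.
\begin{enumerate}[(i)]
\item Given $V$, $C$ and $j$, only finitely many subgroups occur as the term $U_j$ of a $(V,C)$-path.
\item Every subsequence of a tidy sequence is tidy.
\item If $(U_0,\dots,U_n)$ is tidy, then $P_{U_n}P_{U_{n-1}}\cdots P_{U_0} = P_{U_n}P_{U_0}$ in every representation.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $C^j$ is compact, the subgroup $V_j = \bigcap_{h \in C^j}hVh\inv$ is open. The group $U_j$ is a union of cosets of $V_j$, and it lies in the compact set $C^jC(C^j)\inv$.

(ii) Omitting terms can only enlarge the two factors of $U_j$, and both factors remain inside $U_j$.

(iii) Let $0<j<n$, and put $A = U_0 \cap \dots \cap U_j$ and $B = U_j \cap \dots \cap U_n$. Taking inverses gives $U_j = BA$. Thus $B \times A$ acts transitively on $U_j$ by left and right translation, and this action has only one invariant probability measure. So the Haar measure of $U_j$ is the convolution of those of $B$ and $A$, and $P_{U_j} = P_BP_A$. Since $B \le U_{j+1}$ and $A \le U_0$,
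\[
P_{U_{j+1}}P_{U_j}P_{U_0} = P_{U_{j+1}}P_BP_AP_{U_0} = P_{U_{j+1}}P_{U_0}.
\]
The claim follows by induction.
\end{proof}

\section{Projections along a tidy path}\label{sec:decay}

Say that a path is \defbold{$m$-generating} if any $m+1$ consecutive subgroups $U_j,\dots,U_{j+m}$ on it generate $G$. Throughout this section we assume the following.

\begin{hyp}\label{hyp:generating}
$G$ is a non-compact \tdlc group, and $V$, $C$ and $m \ge 1$ are such that every element of $G \setminus C$ is the end of a tidy $m$-generating $(V,C)$-path.
\end{hyp}

\subsection{The energy of a vector}

A $(V,C)$-path of length $n$ ends in $C^n$. As $G$ is not compact, the paths in Hypothesis~\ref{hyp:generating} can be arbitrarily long. In particular $G$ is generated by finitely many compact open subgroups, say $K_1,\dots,K_r$. Given a representation $\sigma$, define
\[
D = \frac{1}{r}\sum_{i=1}^r(1 - P_{K_i}), \qquad \En(x) = \ip{Dx}{x} = \frac{1}{r}\sum_{i=1}^r\|x - P_{K_i}x\|^2.
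\]
Then $0 \le D \le 1$, and the kernel of $D$ is the space of $G$-invariant vectors. We call $\En(x)$ the \defbold{energy} of $x$.

\begin{lem}\label{lem:energy}
The following hold for all vectors $x$ and $y$, with constants that do not depend on $\sigma$.
\begin{enumerate}[(i)]
\item If compact open subgroups $L_0,\dots,L_m$ generate $G$, there is $c$ such that $\En(x) \le c\max_i\|x - P_{L_i}x\|^2$.
\item If $\Omega \subseteq G$ is compact, there is $c$ such that $\|\sigma(g)x - x\| \le c\,\En(x)^{1/2}$ for all $g \in \Omega$.
\item If $\Omega \subseteq G$ is compact, there is $c$ such that $|\ip{\sigma(g)x - x}{y}| \le c\,\En(x)^{1/2}\En(y)^{1/2}$ for all $g \in \Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose finitely many compact open subgroups $L_i$ generate $G$. The sets $(\bigcup_iL_i)^N$ are open and increase to $G$, so one of them contains any given compact set $\Omega$. By \eqref{eq:fixed} and the triangle inequality,
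\[
\sup_{g \in \Omega}\|\sigma(g)x - x\| \le 2N\max_i\|x - P_{L_i}x\|.
\]
Taking $\Omega = \bigcup_iK_i$ and using \eqref{eq:fixed} again gives (i). Applying the inequality to the subgroups $K_i$ gives (ii).

For (iii), choose $N$ with $\Omega \subseteq \Omega_0^N$, where $\Omega_0 = \bigcup_iK_i$. Write $g = k_1\cdots k_N$ with $k_l \in \Omega_0$, and put $a_l = k_1\cdots k_{l-1}$. Then
\[
\ip{\sigma(g)x - x}{y} = \sum_{l=1}^N\ip{\sigma(k_l)x - x}{\sigma(a_l)\inv y}.
\]
Let $K$ be one of the $K_i$ containing $k_l$. The vector $\sigma(k_l)x - x$ is orthogonal to all $K$-fixed vectors. Hence the $l$-th term has absolute value at most
\[
\|\sigma(k_l)x - x\|\;\|(1 - P_K)\sigma(a_l)\inv y\| = \|\sigma(k_l)x - x\|\;\|y - P_{a_lKa_l\inv}y\|.
\]
The group $a_lKa_l\inv$ lies in the compact set $\Omega_0^{2N}$. By \eqref{eq:fixed} and (ii), the two factors are bounded by constant multiples of $\En(x)^{1/2}$ and $\En(y)^{1/2}$ respectively.
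\end{proof}

Part (iii) is where generation by compact subgroups matters: the bound involves the energy of $y$, and not merely its norm. The next lemma is the usual energy estimate for a perturbed heat equation, in discrete time.

\begin{lem}\label{lem:heat}
Let $D$ be an injective operator on a Hilbert space with $0 \le D \le 1$, and put $\En(x) = \ip{Dx}{x}$. Let $(w_j)_{j \ge 0}$ be a sequence of vectors such that $\sum_j\En(w_j) < \infty$. Suppose there is a constant $c$ such that, for all $j$ and all vectors $y$,
\[
|\ip{w_{j+1} - w_j}{y}| \le c\,\En(w_j)^{1/2}\En(y)^{1/2}.
\]
Then $\|w_j\| \rightarrow 0$.
\end{lem}

\begin{proof}
Put $M = 1 - D$ and $f_j = w_{j+1} - Mw_j = (w_{j+1} - w_j) + Dw_j$. The hypothesis and the Cauchy--Schwarz inequality for $\En$ give
\[
|\ip{f_j}{y}| \le (c+1)\,\En(w_j)^{1/2}\En(y)^{1/2}.
\]
Since $0 \le M \le 1$, we have $D \le 1 - M^2$, and hence
\[
\sum_{k \ge 0}\En(M^ky) \le \sum_{k \ge 0}\big(\|M^ky\|^2 - \|M^{k+1}y\|^2\big) \le \|y\|^2.
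\]
For $n > a$ we have $w_n - M^{n-a}w_a = \sum_{j=a}^{n-1}M^{n-1-j}f_j$. Pairing with a unit vector $y$ gives
\[
|\ip{w_n - M^{n-a}w_a}{y}| \le (c+1)\sum_{j=a}^{n-1}\En(w_j)^{1/2}\En(M^{n-1-j}y)^{1/2} \le (c+1)\Big(\sum_{j \ge a}\En(w_j)\Big)^{1/2}.
\]
As $D$ is injective, the spectral theorem shows that $M^{n-a}w_a \rightarrow 0$ as $n \rightarrow \infty$. Therefore
\[
\limsup_n\|w_n\| \le (c+1)\Big(\sum_{j \ge a}\En(w_j)\Big)^{1/2}.
\]
Now let $a \rightarrow \infty$.
\end{proof}

\subsection{Decay in norm}

\begin{lem}\label{lem:estimates}
There is a constant $c \ge 2$ with the following property. Let $\sigma$ be a representation, let $z$ be a vector and let $(h_j,U_j)_j$ be a finite or infinite $m$-generating $(V,C)$-path. Put
\[
v_j = P_{U_j}\cdots P_{U_0}z, \qquad w_j = \sigma(h_j)\inv v_j.
\]
Then, for all vectors $y$ and whenever the terms are defined,
\begin{align}
\En(w_j) &\le c\,\big(\|w_j\|^2 - \|w_{j+m}\|^2\big), \label{eq:dissipation}\\
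|\ip{w_{j+1} - w_j}{y}| &\le c\,\En(w_j)^{1/2}\En(y)^{1/2}. \label{eq:increment}
\end{align}
\end{lem}

\begin{proof}
Since $v_{l+1}$ is an orthogonal projection of $v_l$, we have $\|v_l - v_{l+1}\|^2 = \|v_l\|^2 - \|v_{l+1}\|^2$. Let $0 \le i \le m$. The vector $v_{j+i}$ is fixed by $U_{j+i}$, so
\[
\|v_j - P_{U_{j+i}}v_j\|^2 \le \|v_j - v_{j+i}\|^2 \le m\sum_{l=j}^{j+m-1}\|v_l - v_{l+1}\|^2 = m\big(\|v_j\|^2 - \|v_{j+m}\|^2\big).
\]
The left-hand side equals $\|w_j - P_{L_i}w_j\|^2$, where $L_i = h_j\inv U_{j+i}h_j$. The groups $L_0,\dots,L_m$ generate $G$. They are also the first terms of the path based at $j$, so by Lemma~\ref{lem:paths}(i) there are only finitely many possibilities for them. Lemma~\ref{lem:energy}(i) now gives \eqref{eq:dissipation}.

Next put $t = h_j\inv h_{j+1} \in C$. Then $L_1 = h_j\inv U_{j+1}h_j \subseteq tCt\inv$, and
\[
w_{j+1} = \sigma(t)\inv P_{L_1}w_j = \int_{L_1}\sigma(t\inv l)w_j\,dl.
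\]
The elements $t\inv l$ all lie in the compact set $CC\inv$. Averaging Lemma~\ref{lem:energy}(iii) over $l \in L_1$ gives \eqref{eq:increment}.
\end{proof}

\begin{prop}\label{prop:decay}
Let $\sigma$ be a representation without non-zero invariant vectors, and let $z$ be a vector. Then
\[
\sup\|P_{U_n}\cdots P_{U_0}z\| \rightarrow 0 \quad \text{as } n \rightarrow \infty,
\]
where the supremum is over all $m$-generating $(V,C)$-paths of length $n$.
\end{prop}

\begin{proof}
The norms $\|P_{U_j}\cdots P_{U_0}z\|$ do not increase along a path. So if the conclusion fails, there are $\delta>0$ and arbitrarily long $m$-generating paths along which all these norms are at least $\delta$.

By Lemma~\ref{lem:paths}(i), the compactness of $C^j$ and a diagonal argument, we can choose a subsequence of these paths in which, for each $j$, both $U_j$ and the coset $h_jV$ are eventually constant. By compactness of $\prod_j C^j$, the elements $(h_j)_j$ accumulate along this subsequence. The conditions on the $h_j$ in Definition~\ref{defn:path} are closed, so we obtain an infinite $m$-generating $(V,C)$-path. In the notation of Lemma~\ref{lem:estimates}, it satisfies $\|w_j\| \ge \delta$ for all $j$.

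Summing \eqref{eq:dissipation} gives $\sum_j\En(w_j) \le cm\|z\|^2$. The operator $D$ is injective because $\sigma$ has no non-zero invariant vectors. By \eqref{eq:increment} and Lemma~\ref{lem:heat}, we have $\|w_j\| \rightarrow 0$, which is a contradiction.
\end{proof}

\subsection{Matrix coefficients}

\begin{thm}\label{thm:criterion}
Assume Hypothesis~\ref{hyp:generating}.
\begin{enumerate}[(i)]
\item Every weakly mixing representation of $G$ is mixing.
\item Every open subgroup of $G$ is compact or has finite index, and no compact open subgroup is normal.
\item If $G$ has no proper open subgroup of finite index, then $G$ has the Howe--Moore property.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Let $\pi$ be weakly mixing, so that $\sigma = \pi \otimes \ol{\pi}$ has no non-zero invariant vectors. By density it is enough to consider vectors $x$ and $y$ fixed by an open subgroup $V'$ of $V$. Let $N$ be the number of left cosets of $V$ that meet $C$.

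Given $g \in G \setminus C$, choose a tidy $m$-generating path $(h_j,U_j)_{0 \le j \le n}$ ending at $g$. Both $U_0$ and $g\inv U_ng$ contain $V$ with index at most $N$. By Lemmas~\ref{lem:average} and~\ref{lem:paths}(iii),
\begin{equation}\label{eq:coefficient}
|\ip{\pi(g)x}{y}|^2 \le N^2\,|V:V'|^2\,\|x\|^2\,\|P_{U_n}\cdots P_{U_0}(y \otimes \ol{y})\|.
\end{equation}
Since $g \in C^n$, the length $n$ tends to infinity as $g$ leaves compact sets. The right-hand side then tends to zero by Proposition~\ref{prop:decay}.

(ii) Let $O$ be an open subgroup of infinite index. All orbits of $G$ on $G/O \times G/O$ are infinite, so $\ell^2(G/O)$ is weakly mixing. By (i) it is mixing. As $O$ fixes $\delta_O$, it follows that $O$ is compact.

Suppose that $K$ is a compact open normal subgroup, and let $N'$ be the number of cosets of $K$ that meet $C$. Take a tidy $m$-generating path of length $n$. Let $A_j$ and $B_j$ be the images in $G/K$ of $U_0 \cap \dots \cap U_j$ and $U_j \cap \dots \cap U_n$. The groups $A_j$ decrease, the groups $B_j$ increase, and all have order at most $N'$. So the pair $(A_j,B_j)$ changes at most $2N'$ times.

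If $n$ is large enough, there are therefore $m+1$ consecutive subgroups $U_j$ with the same finite image $A_jB_j$ in $G/K$. They generate $G$, so $G/K$ is finite. This contradicts the assumption that $G$ is not compact.

(iii) The kernel of a finite-dimensional representation is an open normal subgroup. By (ii) it has finite index, and so it equals $G$. Hence every representation without non-zero invariant vectors is weakly mixing, and (i) applies.
\end{proof}

\section{Open subgroups}\label{sec:open}

To deduce Theorem~\ref{thm:main}, we must show that long stretches of a path generate $G$. Tidiness plays no part in the next lemma.

\begin{lem}\label{lem:generation}
Let $G$ be a compactly generated \tdlc group with no compact open normal subgroup, in which every proper open subgroup is compact. Let $V$ be a compact open subgroup, and let $C = VCV$ be compact. Then there is $m \ge 1$ with the following property. If $h_0,\dots,h_m$ lie in distinct left cosets of $V$ and satisfy $h_{j-1}\inv h_j \in C$ for $1 \le j \le m$, then the groups $h_jVh_j\inv$ generate $G$.
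\end{lem}

\begin{proof}
The kernel of the modular function is open and normal. It cannot be compact, so it equals $G$. Thus $G$ is unimodular.

Write $C = \Sigma V$ with $\Sigma$ finite. Call a word $s_1\cdots s_n$ over $\Sigma$ \defbold{bad} if the partial products $h_j = s_1\cdots s_j$ ($0 \le j \le n$) lie in distinct left cosets of $V$ and the groups $h_jVh_j\inv$ do not generate $G$. Every factor of a bad word is bad.

A sequence as in the statement can be translated on the left so that $h_0 = 1$. Since $VC = \Sigma V$, we can then choose $s_j \in \Sigma$ inductively so that $h_jV = s_1\cdots s_jV$. It is therefore enough to show that bad words have bounded length.

Suppose they do not. Then the infinite words whose finite factors are all bad form a non-empty, closed, shift-invariant subset of $\Sigma^{\mathbb{N}}$. Choose a word $s_1s_2\cdots$ in a minimal such subset. Each of its prefixes occurs in it infinitely often. Put
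\[
h_j = s_1\cdots s_j, \qquad H_n = \grp{h_jVh_j\inv \mid 0 \le j \le n}, \qquad H = \bigcup_nH_n.
\]
The $H_n$ form an ascending chain of proper open subgroups. As $G$ is compactly generated, $H$ is also proper. So $H$ is compact, and $H = H_a$ for some $a$.

There are infinitely many $n$ such that $s_{n+1}\cdots s_{n+a}$ is the same word as $s_1\cdots s_a$. For such $n$ we have $h_{n+j} = h_nh_j$ for $0 \le j \le a$, and so $h_nHh_n\inv \le H$. By unimodularity, $h_nHh_n\inv = H$. The normalizer of $H$ is thus an open subgroup containing infinitely many cosets $h_nV$. It is not compact, so it equals $G$. This makes $H$ a compact open normal subgroup, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
One implication is Lemma~\ref{lem:necessary}. For the other, suppose every proper open subgroup of $G$ is compact. Note that $G$ is not compact, since it has no compact open normal subgroup. Take $(V,C)$ as in Definition~\ref{defn:path}. Enlarging $C$ does no harm, so we may assume $C = VCV$. The set $C$ generates $G$.

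Let $g \in G \setminus C$, and choose a tidy $(V,C)$-path $(h_j,U_j)_{0 \le j \le n}$ of minimal length ending at $g$. We claim that the cosets $h_jV$ are distinct. Suppose $h_iV = h_jV$ with $i<j$.
\begin{itemize}
\item If $j<n$, then $h_i\inv h_{j+1} \in VC = C$, so we can delete the terms $i+1,\dots,j$.
\item If $j=n$, then $i>0$ because $g \notin V$. Now $h_{i-1}\inv h_n \in CV = C$, so we can delete the terms $i,\dots,n-1$.
\end{itemize}
In both cases the shorter path is still tidy by Lemma~\ref{lem:paths}(ii). This contradicts minimality and proves the claim.

Since $U_j \ge h_jVh_j\inv$, the path is $m$-generating, where $m$ is given by Lemma~\ref{lem:generation} and does not depend on $g$. So Hypothesis~\ref{hyp:generating} holds. A proper open subgroup of finite index would be compact, which is impossible as $G$ is not compact. Theorem~\ref{thm:criterion}(iii) completes the proof.
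\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rates}]
We have just seen that Hypothesis~\ref{hyp:generating} holds. Changing $V$ or the generating set affects only the constants. So we may take $V$ to be the subgroup in the hypothesis, and $C \cup C\inv$ to be the generating set.

Let $\sigma = \pi \otimes \ol{\pi}$. By Lemma~\ref{lem:energy}(ii), a sequence of unit vectors with energy tending to zero would be almost invariant. Hence there is $\kappa \in (0,1]$ such that $\En(z) \ge \kappa\|z\|^2$ for all vectors $z$ of $\sigma$. Now \eqref{eq:dissipation} gives $\|w_{j+m}\|^2 \le (1 - \kappa/c)\|w_j\|^2$. Consequently
\[
\|P_{U_n}\cdots P_{U_0}\| \le (1 - \kappa/c)^{\lfloor n/m \rfloor/2}
\]
along every $m$-generating $(V,C)$-path. A path ending at $g$ has length $n \ge |g|$. The required bound thus follows from \eqref{eq:coefficient} when $g \notin C$, and it is trivial for $g \in C$ once $A$ is large. The constants depend on $\pi$ only through $\kappa$.

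Suppose $G$ has property (T). A Kazhdan pair and Lemma~\ref{lem:energy}(ii) then give a single $\kappa$ for all representations without non-zero invariant vectors. If $\pi$ has no such vectors, then it is mixing by Theorem~\ref{thm:main}, and so $\pi \otimes \ol{\pi}$ has none either. Hence $A$ and $\epsilon$ are uniform. The assertion about $L^p(G)$ follows because the Haar measure of $\{g \in G \mid |g| \le n\}$ grows at most exponentially in $n$.
\end{proof}

\section{Geometric actions}

\subsection{Fixators of segments}

Following \cite{Reid}, an isometric action is \defbold{locally discrete} if every point is the centre of a ball of positive radius whose fixator is open. The next proposition shows that tidy paths arise from a version of \cite[Corollary~1.11]{Reid} that is uniform over all geodesics.

\begin{prop}\label{prop:geometric}
Let a \tdlc group $G$ act properly, continuously, cocompactly and locally discretely by isometries on a proper geodesic space $X$. Fix $o \in X$, a real number $\rho \ge 0$ and an integer $t \ge 1$. Given an integer $n \ge 1$ and a geodesic $\gamma: [0,n+t] \rightarrow X$ starting at $o$, let $U_j$ be the fixator of the closed $\rho$-neighbourhood of $\gamma([j,j+t])$.

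Suppose that $(U_0,\dots,U_n)$ is always tidy. Then $G$ has tidy paths, and they can be chosen so that their sequences of subgroups have this form.
\end{prop}

\begin{proof}
Choose $R \ge t+1$ such that every point of $X$ is within distance $R$ of the orbit $Go$. Let $V$ be the fixator of the closed ball of radius $R+t+\rho$ about $o$. This ball is compact, so $V$ is open by local discreteness. Let $C = \{h \in G \mid d(o,ho) \le 2R+1\}$, which is compact and contains $V$.

Given $g \notin C$, take a geodesic $\gamma$ from $o$ to $go$, and put $n = \lfloor d(o,go) \rfloor - t \ge 1$. Set $h_0 = 1$ and $h_n = g$, and choose the other $h_j$ so that $d(h_jo,\gamma(j)) \le R$ holds for all $0 \le j \le n$. Then $h_{j-1}\inv h_j \in C$. The set whose fixator is $U_j$ lies within distance $R+t+\rho$ of $h_jo$, so $h_jVh_j\inv \le U_j$. Finally $U_j$ fixes $\gamma(j)$, so $h_j\inv U_jh_j \subseteq C$.
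\end{proof}

\subsection{Trees}\label{sec:trees}

Let $T$ be a locally finite tree and let $G \le \Aut(T)$ be closed. Removing an edge $e$ leaves two \defbold{half-trees} $Y$ and $Y'$. Write $R(Y)$ for the group of elements of $G$ that fix every vertex outside $Y$. Write $W_e$ for the fixator in $G$ of the closed $(k-1)$-neighbourhood of $e$. Then $G$ has \defbold{property $(P_k)$} if, for every edge $e$,
\[
W_e = (W_e \cap R(Y))\,(W_e \cap R(Y')).
\]

\begin{lem}\label{lem:Pk}
Suppose $G$ has property $(P_k)$, and let $e_0,\dots,e_n$ be the consecutive edges of a geodesic. Then $(W_{e_0},\dots,W_{e_n})$ is tidy. In particular, if $G$ is cocompact then it has tidy paths.
\end{lem}

\begin{proof}
Let $Y$ be the half-tree ahead of $e_j$ and $Y'$ the one behind it. Let $i \le j$. A vertex within distance $k-1$ of $e_i$ either lies outside $Y$ or is within distance $k-1$ of $e_j$. Thus $W_{e_j} \cap R(Y) \le W_{e_i}$. Symmetrically, $W_{e_j} \cap R(Y') \le W_{e_i}$ for $i \ge j$. This proves that the sequence is tidy. The last assertion is Proposition~\ref{prop:geometric}, with $o$ a vertex, $t=1$ and $\rho = k-1$.
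\end{proof}

We use a standard fact \cite{Tits}: a group of automorphisms of $T$ with no hyperbolic element stabilizes a vertex, an edge or an end. In the last case it preserves the horospheres about that end, so it is not cocompact.

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
As $G$ is non-compact and cocompact, it contains a hyperbolic element $g$.

Suppose first that $G$ has a compact open normal subgroup $K$. Then $K\grp{g^2}$ is a proper non-compact open subgroup, and $K$ contains all contraction groups. So (i), (ii) and (iii) all fail. From now on we assume there is no such $K$. Then (i) and (ii) are equivalent by Lemma~\ref{lem:Pk} and Theorem~\ref{thm:main}.

Assume (ii). As in Lemma~\ref{lem:generation}, the group $G$ is unimodular. Let $g$ be any hyperbolic element, and let $E$ be the closure of $\grp{\con(g),\con(g\inv)}$. If $E$ were compact, Lemma~\ref{lem:scale}(ii) and unimodularity would show that $g$ normalizes a compact open subgroup. That subgroup would have non-compact normalizer, and would therefore be normal. So $E$ is not compact.

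Next we show that $E$ has open normalizer (compare \cite{ReidFlat}). Take $U = U_+U_-$ as in Lemma~\ref{lem:scale}(i), and put $L = U_+ \cap U_-$. The compact groups $g^nU_-g^{-n}$ decrease to $L$ as $n \rightarrow +\infty$. Thus $U_- \subseteq \con(g/L) = \con(g)L$, and similarly $U_+ \subseteq \con(g\inv)L$. Since $L$ is compact and normalized by $g$, it normalizes both contraction groups. Hence $U$ normalizes $E$.

The normalizer of $E$ is open and non-compact, so $E$ is normal. For every compact open subgroup $V$, the group $EV$ is open and non-compact, so $EV = G$. As $E$ is closed, $E = G$. This proves (iii).

Assume (iii). The modular function is trivial on contraction groups, so $G$ is unimodular. Let $O$ be a proper open subgroup. If $O$ contained a hyperbolic element $g$, it would contain $\con(g)$ and $\con(g\inv)$, contradicting (iii). So $O$ has no hyperbolic element.

If $O$ stabilizes a vertex or an edge, it is compact. Otherwise it fixes an end, and it is the ascending union of the stabilizers $O_{x_n}$ of the vertices on a ray towards that end. By unimodularity and cocompactness, these compact open subgroups have bounded Haar measure. The union therefore stabilizes, and $O$ is compact. This proves (ii).
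\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:primitive}]
Let $e$ be an edge with ends $a$ and $b$. The hypotheses give $G = G_a \ast_{G_e} G_b$, and this group is not compact.

If the local action at $a$ is imprimitive, take $G_e < K < G_a$ with both inclusions proper. Then $K \ast_{G_e} G_b$ is a proper non-compact open subgroup. If the local action at $a$ is regular, then $G_e$ is normal in $G_a$. The homomorphism $G \rightarrow G_a/G_e$ that kills $G_b$ then has a proper non-compact open kernel. In both cases Lemma~\ref{lem:necessary} shows that the Howe--Moore property fails.

Now suppose both local actions are primitive and not regular. Two distinct edges at a vertex then have distinct stabilizers, each maximal in the stabilizer of the vertex, so together they generate it. Hence the stabilizers of any three consecutive edges generate $G$. By Lemma~\ref{lem:Pk} and Proposition~\ref{prop:geometric}, Hypothesis~\ref{hyp:generating} holds with $m=2$.

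Let $N$ be an open normal subgroup. It contains the fixator of some finite subtree, and so it contains $R(Y)$ for every half-tree $Y$ disjoint from that subtree. There are two $G$-orbits of half-trees, and both contain such a $Y$. So $N$ contains every $R(Y)$. By $(P_1)$ it contains every edge stabilizer, and thus $N=G$. In particular $G$ has no proper open subgroup of finite index, and Theorem~\ref{thm:criterion}(iii) applies.

Finally, a primitive group $F$ that is not regular is generated by its point stabilizers. By \cite[Proposition~3.2.1]{BM1}, the group $U(F)^+$ is then the subgroup of $U(F)$ preserving the bipartition of the tree. It is closed, has property $(P_1)$ and has local action $F$ at every vertex.
\end{proof}

\subsection{Buildings}\label{sec:buildings}

We use two basic facts about buildings \cite[Chapter~5]{AB}. A gallery whose type is a reduced word for $w$ joins chambers at Weyl distance $w$. Conversely, two chambers at Weyl distance $w$ are joined by exactly one gallery of each such type.

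\begin{proof}[Proof of Theorem~\ref{thm:buildings}]
Fix a chamber $c_0$, and let $V = G_{c_0}$. Let $C$ be the union of the stabilizers of the panels of $c_0$. Then $V$ is a compact open subgroup and $C$ is compact. Given $g \notin C$, choose a minimal gallery $c_0,\dots,c_n = gc_0$. Choose $h_j$ with $h_jc_0 = c_j$, taking $h_0 = 1$ and $h_n = g$, and put $U_j = G_{c_j}$. This is a $(V,C)$-path ending at $g$.

To see that it is tidy, let $b \in U_j$. The gallery
\[
c_0,\dots,c_j,\,bc_{j+1},\dots,bc_n
\]
has the same reduced type as the original one. By Weyl-transitivity there is $u \in G_{c_0}$ with $uc_n = bc_n$. By uniqueness, $u$ maps the original gallery to the new one. So $u$ fixes $c_0,\dots,c_j$, while $u\inv b$ fixes $c_j,\dots,c_n$. Thus $b = u(u\inv b)$ is the required factorization.

Suppose $G$ has the Howe--Moore property. Since $W$ is infinite, $G$ is not compact, so (b) follows from Lemma~\ref{lem:necessary}. If $J$ is a proper subset of $S$, the stabilizer of the $J$-residue of $c_0$ is a proper open subgroup, and it is transitive on the chambers of that residue. It is compact by Lemma~\ref{lem:necessary}, so $W_J$ is finite. This gives (a).

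Conversely, assume (a) and (b). Choose $m$ larger than the length of every element of every $W_J$ with $J \neq S$. Then every reduced word of length $m$ involves all of $S$. We claim that the paths above are $m$-generating.

By Weyl-transitivity, the stabilizer of a panel is $2$-transitive on the chambers of that panel, and by thickness there are at least three of these. So the stabilizers of two distinct chambers in a panel generate the stabilizer of the panel. Consequently $H = \grp{U_j,\dots,U_{j+m}}$ contains the stabilizer of each panel crossed by $c_j,\dots,c_{j+m}$, and these chambers all lie in one $H$-orbit. Panels of every type are crossed. Conjugating within $H$, we see that $H$ contains the stabilizers of all the panels of $c_j$. As the building is gallery-connected, $H$ is transitive on chambers, and so $H = G$.

Thus Hypothesis~\ref{hyp:generating} holds, and Theorem~\ref{thm:criterion}(iii) completes the proof.
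\end{proof}

By Theorem~\ref{thm:criterion}(ii), the groups satisfying (a) and (b) have no compact open normal subgroup, so Theorem~\ref{thm:rates} applies to them.

We finish by making the estimates of Section~\ref{sec:decay} explicit for the smallest Burger--Mozes group whose local action is primitive but neither regular nor $2$-transitive.

\begin{ex}\label{ex:pentagon}
Let $F$ be the dihedral group of order $10$, acting on the vertices of a pentagon, and let $G = U(F)^+$, acting on the $5$-regular tree. Let $e$ be an edge with ends $a$ and $b$. Let $\sigma$ be a representation without non-zero invariant vectors, and write $P = P_{G_e}$. Define the energy using $K_1 = G_a$ and $K_2 = G_b$.

Every $g \notin G_e$ is a product $t_n\cdots t_1$, with the $t_j$ taken alternately from $G_a \setminus G_e$ and $G_b \setminus G_e$. The edges $e,\ t_ne,\ t_nt_{n-1}e,\dots$ form a geodesic. So Lemmas~\ref{lem:Pk} and~\ref{lem:paths}(iii) give
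\[
P\sigma(g)P = T_n\cdots T_1, \qquad \text{where } T_j = P\sigma(t_j)P.
\]
Let $\mathcal{H}_j$ be the space of vectors fixed by whichever of $G_a$ and $G_b$ contains $t_j$. On the $G_e$-fixed vectors, $T_j$ acts through the Hecke algebra of the pentagon. It is the identity on $\mathcal{H}_j$. On the orthogonal complement of $\mathcal{H}_j$ it is self-adjoint, with spectrum contained in $\{\cos(2\pi/5),\cos(4\pi/5)\}$, and so it has norm at most $\lambda = \cos(\pi/5) < 1$.

Now take an infinite alternating sequence $(t_j)$ and a $G_e$-fixed vector $w_0$. Put $w_j = T_jw_{j-1}$, and let $\alpha_j$ be the distance from $w_{j-1}$ to $\mathcal{H}_j$. Then
\[
\|w_{j-1}\|^2 - \|w_j\|^2 \ge (1 - \lambda^2)\alpha_j^2,
\]
so $\sum_j\alpha_j^2 < \infty$. The difference $w_j - w_{j-1}$ is orthogonal to $\mathcal{H}_j$ and has norm at most $2\alpha_j$. It follows that
\[
\En(w_{j-1}) \le \alpha_j^2 + (2\alpha_j + \alpha_{j+1})^2, \qquad |\ip{w_j - w_{j-1}}{y}| \le 4\,\En(w_{j-1})^{1/2}\En(y)^{1/2}.
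\]
By Lemma~\ref{lem:heat}, $\|w_j\| \rightarrow 0$. Only four different operators $T_j$ occur, so by K\H{o}nig's lemma the convergence is uniform over all sequences $(t_j)$. In other words, $\|P\sigma(g)w_0\| \rightarrow 0$ as $g \rightarrow \infty$.

Taking $\sigma = \pi \otimes \ol{\pi}$ and applying Lemma~\ref{lem:average}, we see that every weakly mixing representation $\pi$ is mixing. The group $G$ has no proper open normal subgroup, so it has the Howe--Moore property.
\end{ex}

\end{document}
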